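\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\Zb}{{\mathbb Z}}
\newcommand{\Eb}{{\mathbb E}}
\newcommand{\Pb}{{\mathbb P}}
\newcommand{\Rb}{{\mathbb R}}
\newcommand{\Nb}{{\mathbb N}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\TC}{{\rm TC}}
\newcommand{\law}{{\rm law}}
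\newcommand{\dist}{{\rm dist}}
\newcommand{\eps}{\varepsilon}

\allowdisplaybreaks

\begin{document}

\title{Spatial coupling, local algorithms, and sofic entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A process on a free group is typical if it can be modelled on a uniformly random sofic approximation. In general such models cannot be produced by local algorithms. We show that this obstruction disappears when the sofic approximation carries a slowly varying random height function. Every typical process is then modelled by a local algorithm, and its sofic entropy is at least its $f$-invariant, whatever the other features of the approximation. As a consequence, the independence ratio of the random $d$-regular graph is exactly the supremum of the densities of those independent sets in the $d$-regular tree which are factors of i.i.d.\ labels and a tree-indexed random walk on a circle.
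\end{abstract}

\maketitle

\section{Introduction}

Sofic entropy, introduced by Bowen \cite{Bow10} and extended to general actions by Kerr and Li \cite{KL11}, counts the ways in which a measure-preserving action can be modelled on the finite sets of a sofic approximation. The definition does not say how to find a model, or whether there is one. For amenable groups both matters are settled by the proof in \cite{KL13} that sofic and classical entropy agree (see also \cite{Bow12}). There a Rokhlin lemma cuts an arbitrary sofic approximation into F{\o}lner sets, which are then filled in separately. The construction is local, it is indifferent to the global structure of the approximation, and it yields as many models as the classical entropy predicts.

For free groups the natural prediction is Bowen's $f$-invariant \cite{Bowf}, which is the growth rate of the expected number of models on a uniformly random sofic approximation \cite{Bowa}. The processes which actually have models on such an approximation are called typical \cite{BS,BBS,Shr}. They encode the solutions of all local optimization problems on random regular graphs. Hatami, Lov\'asz, and Szegedy \cite{HLS} conjectured, in effect, that these models too can be built locally, that is, that every typical process is a limit of factors of i.i.d. This was disproved by Gamarnik and Sudan \cite{GS}. In fact, in large degree local algorithms find independent sets of only half the maximum size \cite{RV}, and there are simple algebraic counterexamples as well \cite{ABS}. The models of a typical process are usually obtained from moment computations, which say nothing about other sofic approximations. Backhausz and Szegedy \cite{BS} asked whether they exist on all of them.

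The aim of this paper is to show that a single piece of extra structure, the same for all processes, restores the local construction. Consider the random walk on the circle $\Rb/L\Zb$ indexed by the Cayley tree, with increments of density $\frac12\exp(-|c|)$. We call a sofic approximation {\it coupled} if it models this walk for every $L$, and we think of the models as height functions. Every sofic approximation has a coupled extension. We prove that every typical process is approximated, as $L\to\infty$, by factors of the heights and i.i.d.\ labels which are nearly independent of the heights (Theorem~\ref{T-local}). Moreover, its sofic entropy along every coupled approximation is at least its $f$-invariant (Theorem~\ref{T-entropy}). The heights do not make the underlying problems trivial: the supremum of the densities of the independent sets obtainable in this way is exactly the independence ratio of the random regular graph (Theorem~\ref{T-independent}). On random graphs with heights, local algorithms therefore find nearly maximum independent sets. We prove no upper bound for the sofic entropy along a general coupled approximation.

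The terminology comes from spatial coupling in coding theory \cite{FZ}. Kudekar, Richardson, and Urbanke \cite{KRU} proved that arranging a code along a line allows belief propagation to decode up to the optimal threshold. In decoding there is a planted solution to be recovered, whereas here a solution has to be created. For problems of the latter kind, coupled constraint satisfaction problems were studied by Hassani, Macris, and Urbanke \cite{HMU}, unit clause propagation on them was analyzed in \cite{AHMU}, and Aref, Macris, and Vuffray \cite{AMV} gave numerical evidence that decimation guided by belief propagation \cite{MRS} approaches the rate-distortion bound for coupled codes. To our knowledge no general theorem was available. The difficulty is that a sampling algorithm feeds its own errors into all of its later decisions.

After some preliminaries in Section~\ref{S-prelim}, we reduce to the case of Markov chains in Section~\ref{S-Markov} by means of a transportation inequality in the spirit of Marton \cite{Mar}. Its proof follows the scheme of Otto and Villani \cite{OV}, with a variational principle as in \cite{Eke} replacing the heat flow. In Section~\ref{S-sweep} we describe a sweep, which reveals the chain in order of height while neighbours exchange what they know. Conditioning on a random past goes back to Kieffer \cite{Kie}; for trees see \cite{AP}. In Section~\ref{S-saturation} we show that a sweep uses hardly more entropy than the $f$-invariant. This is a form of threshold saturation, related to the potential function method of \cite{KYMP}, and it uses the pinning device of \cite{Mon}. The heart of the paper is Section~\ref{S-simulation}, where the sweep is simulated by a local algorithm. Rejection sampling keeps the law of the data at each vertex exactly right, so that errors do not propagate. A shift of the height increments shows that information arrives at a singular set of times, and this makes the rejections rare. The main theorems are deduced in Sections~\ref{S-main} and \ref{S-independent}.

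We close the introduction by fixing notation. Throughout, $G$ is a free product of finitely many copies of $\Zb$ and $\Zb/2\Zb$, with identity $e$ and standard symmetric generating set $S$, and $d=|S|\geq 3$. We identify $G$ with the $d$-regular tree with edges $\{g,gs\}$, and write $B_R$ for the ball of radius $R$ around $e$. For adjacent $u,v$, the {\it branch} $T_{uv}$ is the component of $u$ after the edge $\{u,v\}$ is removed. A {\it process} with compact metrizable alphabet $A$ is a translation-invariant Borel probability measure on $A^G$, or a random element $X=(X_g)_{g\in G}$ with such a law. Alphabets are finite unless they are circles. The {\it edge laws} of $X$ are the laws of $(X_e,X_s)$ for $s\in S$. A {\it randomized factor} of $X$ is a finite-valued process which is an equivariant measurable function of $X$ and of independent uniform labels on the vertices. Independent variables on the edges can be manufactured from such labels.

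We write $H$ for Shannon entropy, $I$ for mutual information, and $\|\cdot\|$ for total variation distance. The total correlation of $\sigma$-algebras or random variables is
\[
\TC(\cA_1,\dots,\cA_k)=\sum_{i=2}^k I(\cA_i;\cA_1\vee\dots\vee\cA_{i-1}).
\]
It is symmetric and monotone in its arguments.

\section{Typical processes and coupled sofic approximations}\label{S-prelim}

For a map $\sigma:G\to\Sym(V)$ with $V$ finite we write $v\cdot g=\sigma_{g^{-1}}(v)$. The {\it empirical measure} of $x\in A^V$ is the law of $(x_{v\cdot g})_{g\in G}$ for a uniformly random $v\in V$. Given a set $\cO$ of probability measures on $A^G$, let $\Omega(\cO,\sigma)$ be the set of all $x$ with empirical measure in $\cO$. The entropy of a process $\mu$ along a sofic approximation $\Sigma=\{\sigma_n:G\to\Sym(V_n)\}$ is
\[
h_\Sigma(\mu)=\inf_{\cO}\limsup_{n\to\infty}\frac{1}{|V_n|}\log|\Omega(\cO,\sigma_n)|,
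\]
where $\cO$ ranges over the weak$^*$ neighbourhoods of $\mu$ \cite{Bow10,KL13}. For possibly random $\sigma_n$ and $x_n$ we write $(\sigma_n,x_n)\to\mu$ if the empirical measures converge to $\mu$ in probability. Here $n$ may run through a subsequence.

If $X$ has law $\mu$, let $\mu^R$ be the law of the block process $g\mapsto(X_{gw})_{w\in B_R}$, and set
\[
F(\mu)=H(X_e)-\frac12\sum_{s\in S}I(X_e;X_s),\qquad f(\mu)=\inf_{R\geq0}F(\mu^R).
\]
Thus $f$ is the $f$-invariant, and it is upper semicontinuous. A labelling $z$ by elements of $A^{B_R}$ is {\it consistent} on the edge from $v$ to $v\cdot s$ if $z_v(sw)=z_{v\cdot s}(w)$ whenever $w,sw\in B_R$. If $z$ is consistent along the path from $v$ to $v\cdot w$, where $w\in B_R$, then $z_v(w)=z_{v\cdot w}(e)$.

Let $\Hom_n$ be the set of homomorphisms $G\to\Sym(n)$ under which the involutions in $S$ have no fixed points; if there are such involutions we take $n$ even. Its elements are the perfect matchings of the {\it half-edges} $(v,s)$ in which direction $s$ is matched with direction $s^{-1}$. Suppose that a set of half-edges is divided into boundedly many classes $\alpha$, each within a single direction and of size $N_\alpha$. The number of its matchings in which $N_{\alpha\alpha'}$ members of class $\alpha$ are matched into class $\alpha'$ is, if nonzero,
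\begin{equation}\label{E-count}
n^{O(1)}\prod_\alpha N_\alpha!\Big/\prod_{\alpha,\alpha'}(N_{\alpha\alpha'}!)^{1/2}.
\end{equation}
It follows that the number of pairs $(\sigma,x)$ with prescribed attainable edge frequencies is $n^{O(1)}|\Hom_n|\exp(nF)$, where $F$ is evaluated at these frequencies. For a random pair in $\Hom_n\times A^n$ we put
\[
\cE(\sigma,x)=\frac1n\big(H(\sigma,x)-\log|\Hom_n|\big),
\]
and we define $\cE(\sigma)$ similarly. The following lemma is a version of the main result of \cite{Bowa}.

\begin{lemma}\label{L-annealed}
If $(\sigma_n,x_n)\to\mu$ then $\limsup_n\cE(\sigma_n,x_n)\leq f(\mu)$, and there is such a sequence with $\cE(\sigma_n,x_n)\to f(\mu)$. Moreover $F(\mu^R)\to f(\mu)$ as $R\to\infty$.
\end{lemma}

\begin{proof}
The inequality follows by applying the above count to the $R$-block labelling associated with $x_n$, since there are only polynomially many possible frequencies. Conversely, choose $(\sigma_n,z_n)$ uniformly among the pairs with prescribed edge frequencies within $O(1/n)$ of the edge laws of $\mu^R$, and put $x_{n,v}=z_{n,v}(e)$. Then $z_n$ is consistent on all but $O(1)$ edges. Hence the empirical measure of $x_n$ converges to $\mu$ on $B_R$, and $\cE(\sigma_n,x_n)\to F(\mu^R)$. Diagonalizing, we obtain $(\sigma_n,x_n)\to\mu$ with $\cE(\sigma_n,x_n)\to\limsup_RF(\mu^R)$. Both remaining assertions now follow from the inequality.
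\end{proof}

\begin{definition}
For $\sigma$ uniform in $\Hom_n$ we set
\[
\lambda(\mu)=-\inf_\cO\limsup_{n\to\infty}\frac1n\log\Pb\big(\Omega(\cO,\sigma)\neq\emptyset\big)\in[0,\infty],
\]
where $\cO$ ranges over the neighbourhoods of $\mu$. We say that $\mu$ is {\it typical} if $\lambda(\mu)=0$.
\end{definition}

This is formally the weakest notion of typicality. By the Borel--Cantelli lemma it holds whenever $h_\Sigma(\mu)\neq-\infty$ with positive probability for a uniformly random $\Sigma$.

We will use two standard facts. First, if $\cE(\sigma_n)$ is bounded below then $\{\sigma_n\}$ is a sofic approximation in probability. This is because having linearly many disjoint cycles of bounded length is superexponentially unlikely under the uniform measure: in an edge-by-edge exploration each of them closes with conditional probability $O(1/n)$ (cf.\ \cite[Lemma 3.1]{ABL}). Second, if $\{\sigma_n\}$ is a sofic approximation in probability, $(\sigma_n,x_n)\to\mu$, and $Y$ is a randomized factor of $\mu$, then there are $y_n$ with $(\sigma_n,y_n)\to Y$. To see this, adjoin independent labels and approximate $Y_e$ in probability by functions of finitely many coordinates which are almost everywhere continuous.

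\begin{lemma}\label{L-rate}
\begin{enumerate}
\item If $(\sigma_n,x_n)\to\mu$ then $\lambda(\mu)\leq-\liminf_n\cE(\sigma_n)$.
\item Every randomized factor $Y$ of $\mu$ satisfies $F(Y)\geq f(Y)\geq-\lambda(\mu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The relative entropy of $\sigma_n$ with respect to the uniform measure is $-n\cE(\sigma_n)$. For every nonempty $E\subseteq\Hom_n$ it is at least $\Pb(\sigma_n\in E)\log(|\Hom_n|/|E|)-\log2$. Taking $E=\{\sigma:\Omega(\cO,\sigma)\neq\emptyset\}$ gives (1).

For (2) we may assume $\lambda(\mu)<\infty$. Taking $\sigma_n$ uniform on such sets $E$, with $\cO$ shrinking along a suitable subsequence, we obtain $(\sigma_n,x_n)\to\mu$ with $\cE(\sigma_n)\geq-\lambda(\mu)-o(1)$. By the two facts above there are $y_n$ with $(\sigma_n,y_n)\to Y$, and Lemma~\ref{L-annealed} applies.
\end{proof}

Let $c(u,v)=-c(v,u)$ be real random variables, independent over the edges of the tree, with density $\frac12\exp(-|c|)$. For $L\in\Nb$ let $\omega_L$ be the law of the $\Rb/L\Zb$-valued process $(t_v)_{v\in G}$ in which $t_e$ is uniform and independent of $c$, and $t_v-t_u=c(u,v)$ modulo $L$ for adjacent $u,v$.

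\begin{definition}
A sofic approximation $\{\sigma_n:G\to\Sym(V_n)\}$ is {\it coupled} if for every $L\in\Nb$ there are maps $t^n:V_n\to\Rb/L\Zb$ with $(\sigma_n,t^n)\to\omega_L$.
\end{definition}

To get an example, start from any sofic approximation with $\sigma_n\in\Hom_n$. Put independent copies of $c$, rounded to the nearest point of $m^{-1}\Zb$, on its edges, and pass to the associated cyclic cover with fibre $m^{-1}\Zb/m!\Zb$. If $m\to\infty$ slowly then the result is almost surely coupled. The product of an arbitrary sofic approximation with a coupled one is again coupled.

\section{Reduction to Markov chains}\label{S-Markov}

A process is a {\it Markov chain} if, given its value at a vertex, its restrictions to the $d$ branches at that vertex are independent. A Markov chain is determined by its edge laws, and we call it {\it positive} if these have full support. For $\sigma,\sigma'\in\Hom_n$ let $\dist(\sigma,\sigma')$ be $1/n$ times the number of half-edges whose partners under $\sigma$ and $\sigma'$ differ.

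We will modify $\sigma$ by {\it rematchings} of the following kind. Using a rule of bounded range which depends on a labelling $z$ and on independent random choices, we release some edges and give each of their half-edges one of finitely many colours. A colour determines a direction $s$ and has a conjugate colour of direction $s^{-1}$. We match the half-edges of conjugate colours uniformly at random as far as their numbers permit, and then match the leftover ones uniformly at random, respecting directions.

Suppose that $(\sigma_n,z_n)\to\nu$, that $\cE(\sigma_n)$ is bounded below, and that conjugate colours have equal limiting densities. Then the rematched pairs converge to a process which depends only on $\nu$ and the rule. Indeed, explore the new graph from a random vertex. One first sees the $\nu$-process cut off at the released edges. Each released half-edge leads to an almost uniform half-edge of the conjugate colour, and hence to an independent copy of the cut process as seen from such a half-edge, and so on. Explorations from two random vertices are asymptotically independent, which gives convergence in probability.

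\begin{lemma}\label{L-transport}
Suppose that $(\sigma_n,z_n)\to\nu_0$ and that $\cE(\sigma_n,z_n)$ is bounded below. Then there are random $\sigma_n'\in\Hom_n$ such that $(\sigma_n',z_n)$ converges to the Markov chain with the edge laws of $\nu_0$, $\cE(\sigma_n',z_n)\geq\cE(\sigma_n,z_n)-o(1)$, and
\[
\limsup_n\Eb\,\dist(\sigma_n,\sigma_n')\leq3\sqrt{d\,(F(\nu_0)-f(\nu_0))}.
\]
\end{lemma}

\begin{proof}
Write $D(\nu)=F(\nu)-f(\nu)\geq0$. Let $\cK$ be the set of pairs $(\nu,a)$, where $\nu$ has the edge laws of $\nu_0$, for which there are $\sigma_n'$ with
\[
(\sigma_n',z_n)\to\nu,\qquad\cE(\sigma_n',z_n)\geq\cE(\sigma_n,z_n)-o(1),\qquad\limsup_n\Eb\,\dist(\sigma_n,\sigma_n')\leq a.
\]
This set contains $(\nu_0,0)$ and is closed, by diagonalization. Hence the lower semicontinuous function $a+3\sqrt{dD(\nu)}$ attains its minimum on $\cK$, and the minimum is finite by Lemma~\ref{L-annealed}. It suffices to show that at a minimizer $(\nu,a)$ the process $\nu$ is a Markov chain.

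Let $Z$ have law $\nu$. Let $I_s^k$ be the mutual information between the restrictions of $Z$ to $B_k\cap T_{es}$ and $sB_k\cap T_{se}$, and set $K_\infty=\lim_k\sum_s(I_s^k-I_s^0)$. These two sets partition $B_k\cup sB_k$, and so
\[
F(\nu^k)=H(Z_{B_k})-\sum_sH(Z_{B_k}\mid Z_{B_k\cap T_{es}})-\frac12\sum_sI_s^k\geq H(Z_e)-\frac12\sum_sI_s^k
\]
by the chain rule. Thus $K_\infty\geq2D(\nu)$. If $K_\infty=0$ then $\nu$ is a Markov chain. Assume therefore that $K_\infty>0$.

Mark each edge independently with probability $\delta$. Define the class of a marked half-edge $(v,s)$ to consist of $s$ and the labelled $k$-neighbourhood of $v$, unrolled to a tree, in the graph of unmarked edges. Let $P_s(\alpha,\alpha')$ be the limiting law of the pair of classes on a marked edge of direction $s$. Let $Q_s$ be the law obtained by drawing the two root labels from the edge law and then drawing the two classes independently, each conditioned on its root label. Then $P_s$ and $Q_s$ have the same marginals and give the same law to the pair of root labels. The relative entropy of $P_s$ with respect to $Q_s$ is
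\[
K_s=H(Q_s)-H(P_s)=I_{P_s}(\alpha;\alpha')-I_s^0,
\]
which tends to $I_s^k-I_s^0$ as $\delta\to0$. Fix $k$ and $\delta$ so that $K=\sum_sK_s$ is positive and at least $D(\nu)$.

Release a marked edge with classes $(\alpha,\alpha')$ with probability $(1-Q_s/P_s)^+(\alpha,\alpha')$. Give a released half-edge of class $\alpha$ the colour $(\alpha,\alpha'')$, conjugate to $(\alpha'',\alpha)$, with probability proportional to $(Q_s-P_s)^+(\alpha,\alpha'')$. Edges with $P_s(\alpha,\alpha')=0$ are not released. After the rematching the classes on the marked edges have limiting law $Q_s$, and the edge laws are unchanged. By Pinsker's inequality the limiting distance moved is at most
\[
\delta\sum_s\|P_s-Q_s\|\leq\delta\sqrt{dK/2}.
\]

We claim that this operation increases $\cE$ by at least $\delta K/2-o(1)$, for any sequence converging to $\nu$ with $\cE$ bounded below. Condition on the labels, the unmarked edges, and the counts $N_{\alpha\alpha'}$ before and after. The operation commutes with the class-preserving permutations of the marked half-edges, and these act transitively on the matchings with given counts. Thus the new counts are independent of the old matching given the rest of the conditioning, and the uniform measure is carried to the uniform measure. Relative entropy with respect to the uniform measure therefore does not increase. By \eqref{E-count}, the logarithm of the number of available matchings increases by $n\delta K/2+o(n)$ in expectation, while the counts have entropy $O(\log n)$. Finally, the conditional entropy of the set of marked half-edges given the labelled graph is exactly $\frac{dn}2H(\delta,1-\delta)$ before the operation, and at most this afterwards. The claim follows.

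Let $\nu'$ be the new limit. Applying the claim to a sequence witnessing $(\nu,a)\in\cK$, we see that $(\nu',a+\delta\sqrt{dK/2})\in\cK$. Applying it to the optimal sequence of Lemma~\ref{L-annealed}, we see that $D(\nu')\leq D(\nu)-\delta K/2$. In particular $D(\nu)>0$, and
\[
3\sqrt{dD(\nu)}-3\sqrt{dD(\nu')}\geq\frac{3\delta K\sqrt d}{4\sqrt{D(\nu)}}\geq\frac34\delta\sqrt{dK}>\delta\sqrt{dK/2}.
\]
This contradicts minimality.
\end{proof}

Given $\mu$, $R$, and $\delta\in(0,1)$, let $\pi$ and $\pi_s$ be the one-site law and the edge laws of $\mu^R$. We write $\mu^{R,\delta}$ for the positive Markov chain, with alphabet the support of $\pi$, whose edge laws are $(1-\delta)\pi_s+\delta\,\pi\times\pi$.

\begin{proposition}\label{P-Markov}
Let $\mu$ be typical and let $\eps>0$. Then for all sufficiently large $R$ we have $\lambda(\mu^{R,\delta})\leq\eps$ for every $\delta\in(0,1)$.
\end{proposition}

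\begin{proof}
Let $\cO_1\supseteq\cO_2\supseteq\cdots$ be a neighbourhood base at $\mu$. Along a subsequence there are random $\sigma_n$ with $\cE(\sigma_n)\to0$ such that, for each $i$, the set $\Omega(\cO_i,\sigma_n)$ is surely nonempty for large $n$. Passing to a further subsequence, we may assume that the limits $a_i=\lim_nn^{-1}\Eb\log|\Omega(\cO_i,\sigma_n)|$ exist. They decrease to some $a\geq0$. Let $x_n$ be uniform in $\Omega(\cO_{i_n},\sigma_n)$, where $i_n\to\infty$ so slowly that $\cE(\sigma_n,x_n)\to a$.

Put $\eps'=\eps/(1+\log|A|)$ and fix $i$ with $a_i<a+\eps'$. There are a neighbourhood $\cO$ of $\mu$ and a $\theta>0$ such that $\Omega(\cO,\sigma')\subseteq\Omega(\cO_i,\sigma)$ whenever $\dist(\sigma,\sigma')<\theta$. Let $R$ be so large that $3\sqrt{d(F(\mu^R)-f(\mu))}<\eps'\theta$ and that $\cO$ contains all measures sufficiently close to $\mu$ on $B_R$. Let $z_n$ be the $R$-block labelling associated with $(\sigma_n,x_n)$. Since $f(\mu^R)=f(\mu)$, Lemma~\ref{L-transport} gives $\sigma_n'$ with $\Pb(\dist(\sigma_n,\sigma_n')\geq\theta)\leq\eps'$ for large $n$.

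With probability tending to one, $z_n$ is consistent on all but $o(n)$ edges of $\sigma_n'$. Therefore $H(z_n\mid\sigma_n',x_n)=o(n)$, and $x_n\in\Omega(\cO,\sigma_n')$ with probability tending to one. It follows that
\[
\limsup_n\frac1nH(z_n\mid\sigma_n')\leq a_i+\eps'\log|A|\leq a+\eps.
\]
As $\cE(\sigma_n',z_n)\geq a-o(1)$, we get $\cE(\sigma_n')\geq-\eps-o(1)$.

Now release each edge of $\sigma_n'$ independently with probability $\delta$, and rematch using the directions as colours. This is a symmetric Markov kernel on $\Hom_n$, so it does not decrease $\cE(\sigma_n')$. The labelled graphs now converge to $\mu^{R,\delta}$, and Lemma~\ref{L-rate}(1) finishes the proof.
\end{proof}

\section{Sweeps}\label{S-sweep}

In Sections~\ref{S-sweep}--\ref{S-simulation}, $X$ is a positive Markov chain with alphabet $A$, law $\nu$, and one-site law $\pi$, and we assume that $\lambda(\nu)<\infty$. We put $I_s=I(X_e;X_s)$. We also fix a map $\varphi$ from $A$ to another finite set, whose only role is in the counting of models.

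A sweep has six parameters: a lag $b>0$, a pinning probability $p\in(0,1)$, a window $W\in(0,\infty]$, a closing rate $\eta\geq0$, a period $\tau\in(0,1)$, and a length $L\in\Nb\cup\{\infty\}$. If $L$ is finite then so is $W$. The sweep takes place in a random {\it environment}, independent of $X$, with the following independent ingredients.
\begin{enumerate}
\item Heights $t_v$. If $L=\infty$ then $t_e=0$ and $t_v-t_u=c(u,v)$. If $L<\infty$ then $(t_v)$ is the process defining $\omega_L$, with values represented in $[0,L)$, and the edges on which $t_v-t_u\neq c(u,v)$ are {\it closed}.
\item Each edge is in addition closed with probability $1-\exp(-\eta)$. The remaining edges are {\it open}.
\item Each vertex is {\it pinned} with probability $p$.
\item Each directed edge $(u,v)$ has a phase $\theta_{uv}$, uniform in $[0,1]$.
\end{enumerate}
Nothing below is affected by adding a constant to all heights and times, so the normalization $t_e=0$ does not disturb $G$-invariance.

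Fix an environment. Unless stated otherwise, entropies refer to the randomness of $X$ alone, and $\Eb$ averages over the environment. For an unpinned vertex $v$ let $\cN_v(t)$ be the $\sigma$-algebra which is trivial for $t<t_v-b$, is generated by $\varphi(X_v)$ for $t_v-b\leq t<t_v$, and is generated by $X_v$ for $t\geq t_v$. We call these two enlargements {\it revelations}. For pinned $v$ it is generated by $X_v$ at all times.

An open edge $\{u,v\}$ is {\it active} at the times $t\geq\max(t_u,t_v)-W$. A {\it transmission} from $u$ to $v$ occurs at each time in $t_u+\tau(\theta_{uv}+\Zb)$ at which the edge is active, up to time $L+\tau$. Revelations and transmissions are called {\it events}, and almost surely no two are simultaneous. Set
\[
\cP_{uv}(t)=\cN_u(t)\vee\bigvee_{w\sim u,\,w\neq v}\cM_{wu}(t),
\]
where $\cM_{uv}(t)$ is the value of $\cP_{uv}$ at the last transmission from $u$ to $v$ up to time $t$, and is trivial if there is none. We mean the smallest solution of this recursion, in which the data $\cN_w$ are passed along finite chains of transmissions. Thus $\cM_{uv}(t)\subseteq\cP_{uv}(t)$ are what $u$ has told $v$ and what $u$ could tell $v$. Both increase with $t$ and involve only the restriction of $X$ to $T_{uv}$. Put $\cM_v(t)=\bigvee_{u\sim v}\cM_{uv}(t)$.

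The {\it cost} of a transmission from $u$ to $v$ at time $t$ is
\[
\kappa=I\big(\cM_{uv}(t);\cP_{vu}(t)\bigm|\cM_{uv}(t-)\vee\cM_{vu}(t)\big).
\]
It measures how much better $v$ can predict the new message than an observer of the edge can. Let $K$ be the expected total cost of the transmissions into $e$. For unpinned $v$ put
\[
H_v'=H\big(\varphi(X_v)\bigm|\cM_v(t_v-b)\big),\qquad H_v''=H\big(X_v\bigm|\varphi(X_v),\cM_v(t_v)\big),
\]
and $H_v=H_v'+H_v''$. For pinned $v$ put $H_v'=H_v''=0$ and $H_v=\lim_{t\to-\infty}H(X_v\mid\cM_v(t))$. Finally, let
\[
\beta=\lim_{t\to-\infty}\Eb\Big[\TC\big((\cM_{se}(t))_{s\in S}\big)-\frac12\sum_{s\in S}I\big(\cM_{se}(t);\cM_{es}(t)\big)\Big].
\]
Each term is monotone in $t$, and is bounded by the Markov property. If $W<\infty$ then $\beta=0$.

\begin{lemma}\label{L-identity}
We have
\[
\Eb H_e=H(X_e)-\frac12\sum_{s\in S}\Pb(\{e,s\}\text{ is open})\,I_s+\beta+K.
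\]
\end{lemma}

\begin{proof}
Let $\Phi_v(t)$ be the total correlation of $\cN_v(t)$ and the $\cM_{uv}(t)$ for $u\sim v$, and let $\Phi_{uv}(t)=I(\cM_{uv}(t);\cM_{vu}(t))$. At a transmission from $u$ to $v$ these increase by
\[
I\big(\cM_{uv}(t);\cP_{vu}(t)\bigm|\cM_{uv}(t-)\big)\quad\text{and}\quad I\big(\cM_{uv}(t);\cM_{vu}(t)\bigm|\cM_{uv}(t-)\big)
\]
respectively, and the difference is the cost. If $v$ is unpinned, its two revelations increase $\Phi_v$ by $H(X_v)-H_v$ in total. If $v$ is pinned, this is instead the amount by which $\Phi_v(-\infty)$ exceeds the limiting total correlation of the incoming messages.

By the Markov property, the final value of $\Phi_{se}$ is $I_s$ if $\{e,s\}$ is open and zero otherwise, and the final value of $\Phi_e$ is the sum of these. By invariance, the transmissions into $e$ account for exactly half of the expected increase of $\sum_s\Phi_{se}$. The lemma follows by summing the increments of $\Phi_e-\frac12\sum_s\Phi_{se}$ and taking expectations.
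\end{proof}

For $L=\infty$ and a directed edge $(u,v)$ we define
\begin{align*}
\iota(r)&=I\big(\cP_{uv}(t_u+r);X_v\big),\\
\Delta(r,r')&=I\big(\cP_{uv}(t_u+r);\cP_{vu}(t_v+r')\bigm|\cP_{uv}(t_u+r-\tau)\vee\cP_{vu}(t_v+r'-\tau)\big).
\end{align*}
These functions depend only on the environment inside the two branches, and not on $c(u,v)$ or $\theta_{uv}$. The next lemma exploits this: the random increment across an edge keeps its two sides from being synchronized.

\begin{lemma}\label{L-rectangle}
Let $L=\infty$, and let $\sum'$ denote summation over the transmissions from $u$ to $v$ other than the first one, if there is a first one. Then for $a\in\{\frac12,1\}$,
\[
\Eb\sum\nolimits'\kappa^a\leq\frac1{2\tau}\,\Eb\int_{-W}^1\int_{-W}^1\Delta(r,r')^a\,dr\,dr',
\]
and for every $r$,
\[
\int_\Rb\Delta(r,r')\,dr'\leq\tau\big(\iota(r)-\iota(r-\tau)\big).
\]
At most $W/\tau+2$ of the transmissions have nonzero cost, and this last assertion also holds for finite $L$.
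\end{lemma}

\begin{proof}
For $\cA\subseteq\cA'$ and $\cB\subseteq\cB'$ we have
\begin{equation}\label{E-rectangle}
I(\cA';\cB'\mid\cA\vee\cB)=I(\cA';\cB')-I(\cA;\cB')-I(\cA';\cB)+I(\cA;\cB).
\end{equation}
Thus $\Delta(r,r')$ is the increment over a square of side $\tau$ of a function of two variables whose increments over rectangles are nonnegative. If a transmission at time $t$ is not the first, then there is a transmission from $v$ to $u$ during $(t-\tau,t)$. The cost is then the increment over a subrectangle of such a square, so that $\kappa\leq\Delta(t-t_u,t-t_v)$. Both arguments are at least $-W$. If either is at least $\tau$, then the conditioning includes $X_u$ or $X_v$ and $\Delta$ vanishes. This proves the last assertion. Averaging over $\theta_{uv}$ and over $c(u,v)$, whose density is at most $\frac12$, gives the first inequality.

For the second, the sum of $\Delta(r,r')$ over $r'$ in a coset of $\tau\Zb$ telescopes. By the Markov property it is at most $I(\cP_{uv}(t_u+r);X_v\mid\cP_{uv}(t_u+r-\tau))=\iota(r)-\iota(r-\tau)$.
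\end{proof}

\section{The entropy of a sweep}\label{S-saturation}

When the window is infinite, information may arrive from the remote past, and $\beta$ records its effect. We bound $\beta$ by encoding this information in a finite-valued factor.

\begin{lemma}\label{L-remote}
Let $W=L=\infty$ and $\eta=0$, and fix $b$ and $\tau$. Then for all but countably many $p$,
\[
\beta\leq\lambda(\nu)+H(p,1-p)+p\log|A|.
\]
\end{lemma}

\begin{proof}
Couple the pinned sets for all $p$ in the usual increasing way. The functions
\[
J_s(p)=\lim_{t\to-\infty}\Eb\,I\big(\cM_{se}(t);\cM_{es}(t)\big)
\]
are nondecreasing. Fix a common continuity point $p$, let $p'\in(p,1)$, and put $q=(p'-p)/(1-p)$. The word ``pinned'' will refer to $p$. A vertex which is pinned for $p'$ but not for $p$ will be called {\it exposed}. In the rest of this proof the environment is not held fixed, so that laws and entropies of random variables refer to all of the randomness.

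By reverse martingale convergence, the limits
\[
\ell_{uv}(a)=\lim_{t\to-\infty}\Pb\big(X_v=a\bigm|\cM_{uv}(t),\text{ environment}\big)/\pi(a)
\]
exist. By positivity the vectors $\ell_{uv}$ lie in a fixed compact subset $Q$ of $(0,\infty)^A$. The same limit is obtained along $\cP_{uv}(t_u+r)$ as $r\to-\infty$, so $\ell_{uv}$ is a function of $X$ and the environment inside $T_{uv}$. Write $\rho_{uv}$ for its law. Bayes' rule and the Markov property give the following.
\begin{enumerate}
\item[(a)] Given $X$ and the environment outside $T_{uv}$, the law of $\ell_{uv}$ is $\ell(X_v)\rho_{uv}(d\ell)$.
\item[(b)] If $u$ is pinned then $\ell_{uv}$ is a function of $X_u$. Otherwise it is a fixed continuous function of the $\ell_{wu}$ with $w\sim u$, $w\neq v$, since the limiting conditional law of $X_u$ is proportional to $\pi\prod_w\ell_{wu}$.
\item[(c)] $\beta=\Eb\log\sum_a\pi(a)\prod_s\ell_{se}(a)-\frac12\sum_sJ_s(p)$.
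\end{enumerate}

Partition $Q$ into finitely many Borel cells such that $\ell(a)/\ell'(a)\geq(1-q)^{1/d}$ for all $a$ whenever $\ell$ and $\ell'$ lie in the same cell. Let $y_{uv}$ be the cell containing $\ell_{uv}$. Let $o_v$ record whether $v$ is pinned, exposed, or neither, together with $X_v$ in the first two cases. For $w\in T_{uv}$ let $\hat w$ be the neighbour of $w$ in the direction of $v$.

{\bf Claim:} $\ell_{uv}$ is almost surely a function of the $o_w$ for $w\in T_{uv}$ and the $y_{w\hat w}$ for $w\in T_{uv}\setminus\{u\}$.

To prove the claim, let $\cG_k$ be generated by $X$ and the environment for the parameter $p$ on the part of $T_{uv}$ within distance $k$ of $u$. Call the vectors $\ell_{w\hat w}$ with $w$ at distance $k+1$ from $u$ the {\it inputs}. By (b), $\ell_{uv}$ is a function $\Psi_k$ of the inputs and of the positions and labels of the pinned vertices within distance $k$.

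Condition on $\cG_k$ and on the cells of the inputs. By (a) the inputs are then independent. Consider those which enter a given unpinned vertex $w'$ at distance $k$. Their joint law $\zeta_a$ depends only on their cells and on $a=X_{w'}$. By the choice of the cells, $\zeta_a\geq(1-q)\zeta$, where $\zeta$ is the product of the laws $\rho_{ww'}$ conditioned on the respective cells. Now $w'$ is exposed with probability $q$, independently of everything on which we have conditioned. Draw substitute inputs at $w'$ from $(\zeta_a-(1-q)\zeta)/q$ if it is exposed, and from $\zeta$ if not. Inputs at pinned vertices do not affect $\Psi_k$.

Let $\ell^{(k)}$ be the value of $\Psi_k$ on the substitutes. It has the same joint law with $\cG_k$ as $\ell_{uv}$, and hence
\[
\|\ell^{(k)}-\ell_{uv}\|_{L^2}\leq2\,\|\ell_{uv}-\Eb(\ell_{uv}\mid\cG_k)\|_{L^2}\to0.
\]
Since $\ell^{(k)}$ was computed from the variables in the claim and independent randomness, the claim follows.

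Let $m_{uv}$ be the list of the pairs $(o_w,y_{w\hat w})$ for $w\in T_{uv}$ within distance $k$ of $u$. The process $Z_v=(m_{vs,v},m_{v,vs})_{s\in S}$ is a randomized factor of $X$. Since $Z_e$ and $Z_s$ both determine $(m_{se},m_{es})$, invariance gives
\begin{align*}
F(Z)&\leq H(Z_e)-\frac12\sum_sH(m_{se},m_{es})\\
&=H\big((m_{es})_s\bigm|(m_{se})_s\big)-\TC\big((m_{se})_s\big)+\frac12\sum_sI(m_{se};m_{es}).
\end{align*}
We estimate the three terms. The outgoing lists are determined by the incoming ones together with $o_e$ and the $y_{es}$. By the claim, the first term is therefore at most $H(o_e)+o(1)$ as $k\to\infty$. Next, let $\bar\ell_{se}$ be the $\rho_{se}$-average of $\ell$ over the cell $y_{se}$. Then by (a),
\begin{align*}
\TC\big((m_{se})_s\big)\geq\TC\big((y_{se})_s\big)&=\Eb\log\sum_a\pi(a)\prod_s\bar\ell_{se}(a)\\
&\geq\Eb\log\sum_a\pi(a)\prod_s\ell_{se}(a)+\log(1-q).
\end{align*}
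Finally, for every $r$, the list $m_{uv}$ is determined by the environment inside $T_{uv}$, including the exposed set, together with the data $\cP_{uv}(t_u+r)$ of the sweep with parameter $p'$. The environments in the two branches at an edge are independent of each other and of $X$. Letting $r\to-\infty$, we obtain $I(m_{se};m_{es})\leq J_s(p')$.

Combining these estimates with (c) and Lemma~\ref{L-rate}(2), we find that
\[
-\lambda(\nu)\leq H(o_e)-\beta-\log(1-q)+\frac12\sum_s\big(J_s(p')-J_s(p)\big).
\]
It remains to let $p'$ decrease to $p$.
\end{proof}

For $L=\infty$, let $H^*(b,p)$ be the value that $\Eb(H_e'+H_e'')$ takes when $\cM_e(t)$ is replaced by $\bigvee_{w\neq e}\cN_w(t)$. This is the entropy used by a sweep in which communication is instantaneous and unrestricted.

\begin{proposition}\label{P-saturation}
For all $b,\eps>0$ there are arbitrarily small $p$ such that
\[
H^*(b,p)\leq F(\nu)+\lambda(\nu)+\eps.
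\]
\end{proposition}

\begin{proof}
Take $W=L=\infty$ and $\eta=0$. There are no first transmissions, so Lemma~\ref{L-rectangle} with $a=1$ gives $K\leq\frac12d\tau\log|A|$. By Lemma~\ref{L-identity},
\[
H^*(b,p)\leq\Eb H_e\leq F(\nu)+\beta+\tfrac12d\tau\log|A|.
\]
Choose $\tau$ small, and then choose $p$ using Lemma~\ref{L-remote}.
\end{proof}

\section{Local simulation of a sweep}\label{S-simulation}

So far the vertices have exchanged information about a given sample of $X$. They must now invent the sample as they go. Suppose that $L$ is finite, and regard the revelation of $X_v$ at a pinned vertex as an event preceding all transmissions. A transmission is an event at both ends of its edge. The {\it ancestors} of an event are the earlier events at the same vertices, the earlier events at their vertices, and so on.

Almost surely every event has finitely many ancestors. Indeed, otherwise there would be arbitrarily long self-avoiding paths from some vertex whose successive edges carry transmissions at decreasing times in $[-W,L+\tau]$. For a given path of length $k$ and given directions of transmission, the times are independent and uniform modulo $\tau$, so this has probability at most $C^k/(k-1)!$ for a constant $C$. There are at most $(2d)^k$ such choices. In particular all of the $\sigma$-algebras of the sweep are finite.

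\begin{lemma}\label{L-simulation}
Let $L<\infty$, and fix an environment in which every event has finitely many ancestors. Using independent random seeds at the events, one can construct $A$-valued variables $Y_v$, each by a rule involving only the events at $v$ and their ancestors, such that
\begin{enumerate}
\item $Y_v$ has law $\pi$;
\item for each open edge, $\|\law(Y_u,Y_v)-\law(X_u,X_v)\|\leq\sum\sqrt{\kappa/2}$, where the sum is over the transmissions on this edge in both directions;
\item for unpinned $v$, the value $\varphi(Y_v)$ is decided at time $t_v-b$, and its conditional entropy given all seeds other than the one used at this revelation is $H_v'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cD_v(t)=\cN_v(t)\vee\cM_v(t)$, and let $\cC_{uv}(t)=\cM_{uv}(t)\vee\cM_{vu}(t)$, which is contained in both $\cD_u(t)$ and $\cD_v(t)$. We maintain an atom $\xi_v$ of $\cD_v(t)$ for each vertex, and an atom $\gamma$ of $\cC_{uv}(t)$ for each edge. Each end of an edge is either {\it intact} or {\it broken}. It is initially intact, and as long as the end at $v$ is intact we will have $\xi_v\subseteq\gamma$. To {\it refine $\xi_v$ freely} means to replace it by an atom of the enlarged $\sigma$-algebra, drawn from $\nu(\,\cdot\mid\xi_v)$. The rules are as follows.
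\begin{enumerate}
\item[(A)] At a revelation at $v$, refine $\xi_v$ freely.
\item[(B)] At a transmission from $u$ to $v$, the sender first replaces $\gamma$ by an atom $\gamma'\subseteq\gamma$ of the enlarged $\cC_{uv}$. If the end at $u$ is intact, then $\gamma'$ is the atom containing $\xi_u$. Otherwise it is drawn from the law \eqref{E-complement} below.
\item[(C)] If the end at $v$ is broken, the receiver refines $\xi_v$ freely. If it is intact, the receiver replaces $\xi_v$ by $\xi_v\cap\gamma''$, where $\gamma''$ is chosen as follows. With probability $\min\{1,\nu(\gamma'\mid\xi_v)/\nu(\gamma'\mid\gamma)\}$ it equals $\gamma'$. Otherwise the end at $v$ becomes broken, and $\gamma''$ is drawn with probability proportional to $(\nu(\gamma''\mid\xi_v)-\nu(\gamma''\mid\gamma))^+$.
\end{enumerate}
A vertex does not tell its neighbour when an end breaks. Note that if $\gamma'$ has law $\nu(\,\cdot\mid\gamma)$, then the net effect of (C) on $\xi_v$ is a free refinement.

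To complete (B), we associate with each end of an edge, say the end at $v$, a {\it reference chain}. This is a Markov chain whose state consists of $\xi_v$, $\gamma$, and the status of the end. At events at $v$ other than transmissions on this edge, $\xi_v$ is refined freely. At an incoming transmission on this edge, $\gamma'$ is drawn from $\nu(\,\cdot\mid\gamma)$ and (C) is applied. At an outgoing one, (B) is applied. Let $m(\xi)$ be the probability in this chain that the end is intact and $\xi_v=\xi$, and extend $m$ additively to unions of atoms. We show inductively that $m\leq\nu$ and that $\gamma$ is distributed according to $\nu$. Free refinements preserve these properties. So does an incoming transmission, after which the mass of $\xi\cap\gamma'$ is
\[
m(\xi)\min\{\nu(\gamma'\mid\gamma),\nu(\gamma'\mid\xi)\}\leq\nu(\xi\cap\gamma').
\]
At an outgoing transmission from a broken end, we prescribe that $\gamma'\subseteq\gamma$ be drawn with probability
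\begin{equation}\label{E-complement}
\frac{\nu(\gamma')-m(\gamma')}{\nu(\gamma)-m(\gamma)}.
\end{equation}
The denominator is the probability of being broken with the atom $\gamma$. Hence $\gamma'$ has total probability $\nu(\gamma')$, while $m$ is unchanged. This completes the induction. The probability that the end breaks at a given incoming transmission is
\begin{equation}\label{E-break}
\sum_\xi m(\xi)\,\big\|\nu(\,\cdot\mid\xi)-\nu(\,\cdot\mid\gamma)\big\|\leq\sqrt{\kappa/2},
\end{equation}
where $\gamma$ is the atom containing $\xi$ and the distance is taken on the enlarged $\cC_{uv}$. Here we have used $m\leq\nu$ and Pinsker's inequality.

We now return to the actual procedure. We claim that at each transmission from $u$ to $v$, the conditional law of $\gamma'$ given $\gamma$ and all of the seeds used by vertices of $T_{vu}$ is $\nu(\,\cdot\mid\gamma)$. Argue by induction on the number of ancestors. For any edge at $u$, everything that has happened at $u$ is determined by the history of that edge, which its current atom records, and by the seeds on $u$'s side of it. Hence, by the inductive hypothesis, each atom previously received by $u$ had the stated law conditionally on all that had happened at $u$. The end at $u$ has therefore evolved as its reference chain, and $\gamma'$ has conditional law $\nu(\,\cdot\mid\gamma)$ given $\gamma$. Moreover the two sides interact only through the edge. The event that the edge has a given history is thus the intersection of an event concerning the seeds in $T_{uv}$ with an event concerning the seeds in $T_{vu}$, and so the two families of seeds are conditionally independent given $\gamma$. Since $\gamma'$ is a function of $\gamma$ and the first family, the claim follows.

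Consequently every end evolves as its reference chain, and every $\xi_v$ evolves by free refinements. Let $Y_v$ be the value of $X_v$ on the final atom $\xi_v$. This gives (1) and (3). The final atom $\gamma$ of an open edge is distributed according to $\nu$ and determines $(X_u,X_v)$. If both ends are intact then these values are $(Y_u,Y_v)$. Thus (2) follows from \eqref{E-break}.
\end{proof}

Lemma~\ref{L-identity} controls the sum of the costs, but we need the sum of their square roots, and there are about $W/\tau$ terms. Lemma~\ref{L-rectangle} shows that this sum stays bounded as $\tau\to0$. We next show that, apart from the first term, it tends to zero.

Let $L=\infty$. Write $\cP_{uv}^*(t)$ for the join of the $\cN_w(t)$ over those $w\in T_{uv}$ which are connected to $u$ by edges active at time $t$, and put $\iota^*(r)=I(\cP_{uv}^*(t_u+r);X_v)$. This is a bounded nondecreasing function which does not depend on $\tau$.

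\begin{lemma}\label{L-singular}
Fix $b$, $p$, and $W$. For almost every $\eta>0$, almost surely the function $\iota^*$ has derivative zero almost everywhere.
\end{lemma}

\begin{proof}
The function $\Theta(\eta)=\Eb\int_\Rb\iota^*(r)\exp(-|r|)\,dr$ is nonincreasing. Fix a point $\eta$ at which it is differentiable. For $\delta>0$, raise the height of each vertex of $T_{uv}$ by $\delta$ times its distance from $u$, and let $\iota_\delta^*\leq\iota^*$ be the resulting function. In other words, we add $\delta$ to every increment directed away from $u$. Since
\[
\exp(-|c-\delta|)\geq\exp(-\delta)\exp(-|c|),
\]
a shifted increment can be sampled by taking an unshifted one with probability $\exp(-\delta)$, and a sample from some other law otherwise. Closing the edges of the second kind can only decrease the information, and it produces the environment with closing rate $\eta+\delta$. Therefore
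\begin{equation}\label{E-shift}
\Eb\int_\Rb\big(\iota^*(r)-\iota_\delta^*(r)\big)\exp(-|r|)\,dr\leq\Theta(\eta)-\Theta(\eta+\delta).
\end{equation}

On the other hand, fix $k\in\Nb$. Suppose that $t_u+r$ is not among the finitely many times $t_w$, $t_w-b$, $t_w-W$ with $w$ within distance $k$ of $u$. For small $\delta$, whatever is revealed or activated within this distance by time $t_u+r$ is already so by time $t_u+r-k\delta$. Everything farther away has been delayed by at least $k\delta$. Hence $\iota_\delta^*(r)\leq\iota^*(r-k\delta)$ for small $\delta$. Dividing \eqref{E-shift} by $\delta$ and applying Fatou's lemma, we obtain
\[
k\,\Eb\int_\Rb(\iota^*)'(r)\exp(-|r|)\,dr\leq|\Theta'(\eta)|.
\]
As $k$ is arbitrary, the integral vanishes.
\end{proof}

\begin{lemma}\label{L-roots}
Fix $b$, $p$, and $W<\infty$. For almost every $\eta>0$ and every directed edge,
\[
\lim_{\tau\to0}\lim_{L\to\infty}\Eb\sum\nolimits'\sqrt\kappa=0.
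\]
\end{lemma}

\begin{proof}
As seen from $u$, the sweep of length $L$ is obtained from the one with $L=\infty$ by confining it to the component of $u$ among the vertices with heights in $t_u+[-UL,(1-U)L)$, where $U$ is uniform in $[0,1]$. As $L\to\infty$ its $\sigma$-algebras increase to those for $L=\infty$. By \eqref{E-rectangle} each cost converges. The costs are bounded and boundedly many of them are nonzero, so the inner limit is the value for $L=\infty$. By Lemma~\ref{L-rectangle} and the Cauchy--Schwarz inequality, this value is at most
\[
\frac{\sqrt{W+1}}2\,\Eb\int_{-W}^1\Big(\frac{\iota(r)-\iota(r-\tau)}\tau\Big)^{1/2}dr.
\]
The integral is at most $((W+1)\log|A|)^{1/2}$, so it suffices to show that it tends to zero almost surely.

We have $\iota\leq\iota^*$. If $r'<r$, then any finite part of the data generating $\cP_{uv}^*(t_u+r')$ is available in $\cP_{uv}(t_u+r)$ once $\tau$ is small. Thus $\iota\to\iota^*$ at the continuity points of $\iota^*$. Let $r_0<\dots<r_k$ be continuity points with $r_0<-W$ and $r_k>1$. Applying the Cauchy--Schwarz inequality on each subinterval, we see that the limit superior of the integral is at most
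\[
\sum_{i=1}^k(r_i-r_{i-1})^{1/2}\big(\iota^*(r_i)-\iota^*(r_{i-1})\big)^{1/2}.
\]
By Lemma~\ref{L-singular} the measure $d\iota^*$ is singular. Keeping $r_0$ and $r_k$ fixed, we can therefore choose the partition so that intervals of total length at most $\eps$ carry all but $\eps$ of its mass on $[r_0,r_k]$. The sum is then $O(\sqrt\eps)$.
\end{proof}

We write $H(X_e\mid\varphi(X))$ for the entropy of $X_e$ given all of the $\varphi(X_g)$.

\begin{proposition}\label{P-sampler}
Let $\eps>0$. For all sufficiently large $L$ there is an $A$-valued randomized factor $Y$ of the process $t$ with law $\omega_L$ such that the following hold.
\begin{enumerate}
\item The conditional law of $Y_e$ given $t$ is $\pi$, and
\[
\sum_{s\in S}\Eb\,\big\|\law(Y_e,Y_s\mid t)-\law(X_e,X_s)\big\|\leq\sqrt{2d\lambda(\nu)}+\eps.
\]
\item If $\{\sigma_n:G\to\Sym(V_n)\}$ is a coupled sofic approximation, then there are random $y_n\in A^{V_n}$ with $(\sigma_n,y_n)\to Y$ and
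\[
\liminf_{n\to\infty}\frac{H(\varphi\circ y_n)}{|V_n|}\geq F(\nu)-H(X_e\mid\varphi(X))-\eps.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\eps'>0$ be small. Choose $b$ so large that, for $L=\infty$, the expected entropy of $X_e$ given the $\varphi(X_w)$ with $t_w-b<t_e$ is less than $H(X_e\mid\varphi(X))+\eps'$. By Proposition~\ref{P-saturation}, choose $p$ with $p\log|A|\leq\eps'$ and $H^*(b,p)\leq F(\nu)+\lambda(\nu)+\eps'$.

Let $(W,\eta,\tau,L)\to(\infty,0,0,\infty)$ in any manner. Each datum revealed strictly before a given revelation at $e$ then reaches $e$ in time, with probability tending to one. By martingale convergence, for all parameters sufficiently close to this limit we have
\begin{equation}\label{E-near}
\Eb H_e\leq F(\nu)+\lambda(\nu)+3\eps',\qquad\Eb H_e''\leq H(X_e\mid\varphi(X))+2\eps'.
\end{equation}
Within this range choose a finite $W$, then $\eta$ as in Lemma~\ref{L-roots}, then $\tau$, and then any sufficiently large $L$, so that each edge is closed with probability at most $\eps'$ and $\Eb\sum'\sqrt\kappa\leq\eps'$ for each directed edge. Since $\beta=0$, Lemma~\ref{L-identity} gives $\Eb H_e\geq F(\nu)+K$. Together with \eqref{E-near} this yields
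\begin{equation}\label{E-budget}
K\leq\lambda(\nu)+3\eps',\qquad\Eb H_e'\geq F(\nu)-H(X_e\mid\varphi(X))-3\eps'.
\end{equation}

Given $t$, the edges are closed independently, with probabilities depending continuously on the heights of their endpoints in $[0,L)$. Thus the environment can be generated equivariantly from $t$ and independent labels, and Lemma~\ref{L-simulation} defines a randomized factor $Y$ of $t$. The expected costs of the first transmissions into $e$ sum to at most $K$, and by invariance the same holds for those out of $e$. Lemma~\ref{L-simulation}(2) and the Cauchy--Schwarz inequality therefore bound the sum in (1) by $2\sqrt{dK/2}+3d\eps'$. This proves (1) if $\eps'$ is small enough.

For (2), take $t^n$ with $(\sigma_n,t^n)\to\omega_L$, and generate the rest of the environment and the seeds on the graph of $\sigma_n$ by the same rules. Call $v\in V_n$ {\it good} if its $N$-ball is a copy of $B_N$, no two heights or event times in this ball coincide, and the ancestors of the events at $v$ lie in its interior. At good vertices define $y_{n,v}$ by the rule of Lemma~\ref{L-simulation}, and elsewhere arbitrarily. The rule depends on the environment only through finitely many strict inequalities, and so it is almost everywhere locally constant. Let $N\to\infty$ slowly with $n$. Weak convergence and the law of large numbers show that $(\sigma_n,y_n)\to Y$, and that the expected sum of $H_v'$ over the good vertices is $|V_n|(\Eb H_e'+o(1))$.

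Now condition on the environment, and list the good unpinned vertices in order of height. The values $\varphi(y_{n,w})$ preceding $\varphi(y_{n,v})$ do not depend on the seed used at the first revelation at $v$. By the chain rule and Lemma~\ref{L-simulation}(3), $H(\varphi\circ y_n)$ is at least the above expected sum. In view of \eqref{E-budget} this proves (2).
\end{proof}

\section{Sofic entropy in the coupled case}\label{S-main}

The bound in Proposition~\ref{P-sampler}(1) does not depend on the size of the alphabet. This allows us to apply it to the Markov chains of Section~\ref{S-Markov}.

\begin{theorem}\label{T-local}
Let $\mu$ be a typical process, let $R_0\in\Nb$, and let $\eps>0$. Then for all sufficiently large $L$ there is a randomized factor $Z$ of the process $t$ with law $\omega_L$ such that
\[
\Eb\,\big\|\law(Z|_{B_{R_0}}\mid t)-\mu|_{B_{R_0}}\big\|<\eps.
\]
\end{theorem}

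\begin{proof}
Choose $\eps'\in(0,\eps)$ with $|B_{R_0}|(\sqrt{2d\eps'}+2\eps')<\eps$. By Proposition~\ref{P-Markov} there is an $R\geq R_0$ such that $\lambda(\mu^{R,\delta})\leq\eps'$ for all $\delta$. Let $X$ have law $\nu=\mu^{R,\delta}$, and let $\varphi$ be evaluation of a block at $e$. As $\delta\to0$ we have $F(\nu)\to F(\mu^R)\geq f(\mu)$. We also have $H(X_e\mid\varphi(X))\to0$, since $X$ is consistent on all edges of $B_R$ with probability tending to one. Fix $\delta\leq\eps'$ such that
\begin{equation}\label{E-final}
F(\nu)-H(X_e\mid\varphi(X))\geq f(\mu)-\eps'.
\end{equation}

Let $Y$ be given by Proposition~\ref{P-sampler} with $\eps'$ in place of $\eps$, and set $Z_g=\varphi(Y_g)$. The labelling $Y$ is inconsistent on a given edge with probability at most $\delta+\sqrt{2d\eps'}+\eps'$. If it is consistent on all edges of $B_{R_0}$, then $Z|_{B_{R_0}}$ is the restriction of the block $Y_e$. Given $t$, this restriction has law exactly $\mu|_{B_{R_0}}$. The theorem follows from the choice of $\eps'$.
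\end{proof}

In particular, a measure-preserving action all of whose finite-valued factors are typical is weakly contained in the product of a Bernoulli shift with the actions $\omega_L$. Since a randomized factor can be approximated by rules of bounded range, the theorem provides local algorithms which, given the heights, model $\mu$ to any desired accuracy on every coupled sofic approximation. These algorithms produce as many models as the $f$-invariant predicts.

\begin{theorem}\label{T-entropy}
Let $\mu$ be a typical process, and let $\Sigma$ be a coupled sofic approximation of $G$. Then
\[
h_\Sigma(\mu)\geq f(\mu)\geq0.
\]
The same holds with $\liminf$ in place of $\limsup$ in the definition of $h_\Sigma$.
\end{theorem}

\begin{proof}
The second inequality is a case of Lemma~\ref{L-rate}(2). For the first, let $\cO$ be the open set of measures whose marginal on $B_{R_0}$ is at distance less than $\eps$ from that of $\mu$. Take $Y$ and $Z$ as in the preceding proof, so that the law of $Z$ lies in $\cO$. If $y_n$ is as in Proposition~\ref{P-sampler}(2), then $\varphi\circ y_n\in\Omega(\cO,\sigma_n)$ with probability tending to one. By \eqref{E-final},
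\[
\liminf_{n\to\infty}\frac1{|V_n|}\log|\Omega(\cO,\sigma_n)|\geq\liminf_{n\to\infty}\frac{H(\varphi\circ y_n)}{|V_n|}\geq f(\mu)-2\eps.
\]
Now let $\eps\to0$ and $R_0\to\infty$.
\end{proof}

\section{Independent sets in the coupled case}\label{S-independent}

In this section $G$ is the free product of $d$ copies of $\Zb/2\Zb$. Bayati, Gamarnik, and Tetali \cite{BGT} proved that the independence ratio of a random $d$-regular graph, in the configuration model and hence also in the uniform model, converges in probability to a constant $\alpha_d$. As $d\to\infty$ one has $\alpha_d\sim2\log d/d$ \cite{FL}, whereas factor of i.i.d.\ independent sets in the $d$-regular tree have density at most $(1+o(1))\log d/d$ \cite{RV}. Let $i_d(L)$ be the supremum of $\Pb(Z_e=1)$ over the $\{0,1\}$-valued randomized factors $Z$ of $\omega_L$ which are almost surely indicator functions of independent sets.

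For $q\in\Nb$ and even $n$ we define a spatially coupled random graph $\Gamma_{n,L,q}$ as follows. Give each of $n$ vertices an independent uniform height in $(L/q)\Zb/L\Zb$. Give each half-edge the height of its vertex plus an independent exponential variable of mean one, rounded down to the grid. Divide the half-edges into classes according to direction and height, and match each class uniformly within itself. The boundedly many leftovers are matched arbitrarily within their directions. The difference of two independent exponential variables has density $\frac12\exp(-|c|)$. Hence the heights converge to $\omega_L$ as $n\to\infty$ and then $q\to\infty$.

We write $\alpha(\Gamma)$ for the independence number of a graph $\Gamma$. The next lemma is an instance of the interpolation method of \cite{BGT}, which was applied to coupled ensembles in \cite{HMU,GMU}.

\begin{lemma}\label{L-interpolation}
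For all $L$ and $q$ we have $\limsup_nn^{-1}\Eb\,\alpha(\Gamma_{n,L,q})\leq\alpha_d$.
\end{lemma}

\begin{proof}
Condition on the classes, whose proportions $p_i$ we may assume to be bounded away from zero. Let $\eps>0$ and $m=\lfloor(1-\eps)dn/2\rfloor$. For $0\leq k\leq m$, choose $m$ pairs of classes independently: $k$ of them equal to $(i,i)$ with probability $p_i$, and the others equal to $(i,j)$ with probability $p_ip_j$. Assign distinct half-edges from the indicated classes uniformly at random, and call the resulting graph $\Gamma_k$. Outside an event of exponentially small probability, which we may ignore, this is possible and leaves linearly many unused half-edges in every class.

The graphs $\Gamma_k$ and $\Gamma_{k+1}$ are obtained by adding one edge to a common graph. Adding an edge lowers the independence number by one if both of its endpoints belong to every maximum independent set, and otherwise does not change it. Let $a_i$ be the proportion of the unused half-edges of class $i$ which lie at such vertices. The expected losses are $(\sum_ip_ia_i)^2+o(1)$ for $\Gamma_k$ and $\sum_ip_ia_i^2+o(1)$ for $\Gamma_{k+1}$. Summing over $k$ gives $\Eb\,\alpha(\Gamma_m)\leq\Eb\,\alpha(\Gamma_0)+o(n)$.

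All of these graphs are uniform given the number of edges between each pair of classes, and the same is true of the configuration model. By the law of large numbers we can thus realize, with probability tending to one, $\Gamma_m$ as a subgraph of $\Gamma_{n,L,q}$ and $\Gamma_0$ as a subgraph of the configuration model. In the latter case at most $\eps dn/2+1$ edges are missing. Hence the limit superior is at most $\alpha_d+\eps d/2$.
\end{proof}

\begin{theorem}\label{T-independent}
For every $d\geq3$,
\[
\alpha_d=\sup_{L}i_d(L)=\lim_{L\to\infty}i_d(L).
\]
\end{theorem}

\begin{proof}
A randomized factor of $\omega_L$ can be modelled to any desired accuracy on $\Gamma_{n,L,q}$ when $q$ and then $n$ are large. If the factor is an independent set, we obtain an independent set of nearly the same density by discarding the endpoints of the few violated edges. Lemma~\ref{L-interpolation} thus gives $i_d(L)\leq\alpha_d$.

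The graph of a uniform element of $\Hom_n$ is a union of $d$ independent perfect matchings. It is simple with probability bounded away from zero, and conditioned on this it is contiguous to the uniform $d$-regular graph \cite{Jan,MRRW}. With probability bounded away from zero it therefore has an independent set of density at least $\alpha_d-o(1)$. Consider a subsequential limit of the laws of the empirical measures of maximum independent sets. Its support contains a process $\mu$ which is concentrated on independent sets and has density at least $\alpha_d$, and every process in this support is typical. Apply Theorem~\ref{T-local} to $\mu$ with $R_0=1$, and discard the endpoints of violated edges. This shows that $\liminf_Li_d(L)\geq\alpha_d$.
\end{proof}

The proof shows that for every $\eps>0$ there are $L$, $q$, and a rule of bounded range which, given the heights, finds an independent set in $\Gamma_{n,L,q}$ whose expected size is within $\eps n$ of the expected maximum for all large $n$.

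\end{document}
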